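\documentclass[11pt, twoside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amstext}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{defin}[theor]{Definition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{exam}[theor]{Example}
\newtheorem{fact}[theor]{Fact}

\numberwithin{equation}{section}

\newcommand{\tp}{\mathrm{tp}}
\newcommand{\stp}{\mathrm{stp}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\su}{\mathrm{SU}}
\newcommand{\es}{\emptyset}
\newcommand{\meq}{^{\mathrm{eq}}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcX}{\mathcal{X}}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}

\title[Supersimple $\omega$-categorical structures]
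{Supersimple $\omega$-categorical structures have finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mcM$ be an $\omega$-categorical structure with supersimple theory.
The first main result says that $\mcM$ has finite SU-rank.
This was known for groups and for structures which are superstable, 1-based, CM-trivial or homogeneous.
The second main result, from which the first is derived, is a rigidity theorem for internal types.
It implies that if a strong type of finite rank is almost internal to an invariant set,
then any two of its realizations are interalgebraic over that set and the base of the type.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
A countably infinite structure is {\em $\omega$-categorical} if it is, up to isomorphism, the only countable model of its theory.
It is {\em supersimple} if every type in finitely many variables is a nonforking extension of its restriction to some finite set.
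Every such type then has an ordinal valued rank, the SU-rank, and we say that the structure has {\em finite rank} if all these ordinals are finite.
For background see \cite{Kim, Wag}.

Finiteness of the rank is what makes a structure theory possible,
since it allows each element to be analysed, in finitely many steps, in terms of sets of rank~1.
For instance, Koponen \cite{Kop17} interprets certain binary, homogeneous, simple and 1-based structures in random structures,
and her proof starts from finite rank and the coordinatization results of \cite{Djo}.
(Homogeneous structures have finite relational vocabularies here, so they are $\omega$-categorical.)

The prototype of a finiteness theorem is due to Cherlin, Harrington and Lachlan \cite{CHL}.
Together with \cite{Lach} it says that $\omega$-categorical superstable structures have finite rank.
Beyond stability, finite rank has been obtained under additional hypotheses.
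Hart, Kim and Pillay \cite{HKP} proved it for $\omega$-categorical simple structures which are 1-based.
Evans and Wagner \cite{EW} proved it for $\omega$-categorical supersimple groups,
and for $\omega$-categorical supersimple structures which are CM-trivial.
Koponen \cite{Kop16} proved it for binary simple homogeneous structures,
and Baldwin, Freitag and Mutchnik \cite{BFM} for all simple homogeneous structures.
The general problem, left open in \cite{EW}, is the following:

\begin{itemize}
\item[] {\em Does every $\omega$-categorical supersimple structure have finite rank?}
\end{itemize}

\noindent
The superstable structures and the homogeneous structures just mentioned turn out to be 1-based.
This fails in general, because Hrushovski has constructed $\omega$-categorical structures of SU-rank~1 which are not 1-based
(see \cite{Ev, Wag}).
We solve the problem without any assumption on the geometry of forking.

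\begin{theor}\label{first main result}
Every $\omega$-categorical supersimple structure has finite SU-rank.
\end{theor}

\noindent
Supersimplicity cannot be weakened to simplicity, or replaced by stability,
since Hrushovski's $\omega$-categorical stable pseudoplane is not superstable.
For simple structures we get the following dichotomy.

\begin{cor}\label{simple case}
In an $\omega$-categorical simple structure, the SU-rank of a type over a finite set is either finite or undefined.
\end{cor}

\noindent
Theorem~\ref{first main result} is derived from the second main result, which concerns types of finite rank.
The terminology is explained in Section~\ref{Preliminaries}.

\begin{theor}\label{second main result}
Let $\mcM$ be $\omega$-categorical and supersimple, let $A$ be finite, and let $E$ be an $A$-invariant algebraically closed set of imaginaries.
Suppose that $\stp(z/A)$ has finite rank and is almost $E$-internal.\\
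(i) Any two realizations of $\stp(z/A)$ are interalgebraic over $AE$.\\
(ii) If $u \in \acl(AzE)$, then any two realizations of $\stp(u/Az)$ are interalgebraic over $AE$.
\end{theor}

\noindent
Part~(ii) says that a quotient of $z$ cannot move when the parameters from $E$ that define it move.
To deduce Theorem~\ref{first main result}, we show that a type of rank $\omega$ gives rise to quotients which do move.
Example~\ref{projective space} describes the situation in a familiar structure which is not $\omega$-categorical.

Besides basic simplicity theory we use two published results.
One is the group configuration theorem for simple theories \cite{BTW02, BTW04, TW},
and the other is the theorem of Evans and Wagner on subgroups of $\omega$-categorical supersimple groups \cite{EW}.
Toma\v{s}i\'{c} and Wagner \cite{TW} have earlier used the group configuration in $\omega$-categorical theories to study pseudolinear types.
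Obtaining a group from an internal type is the idea of the binding group, which goes back to Zilber and Hrushovski
and was adapted to simple theories in \cite{BW}.

The article has three further sections.
Section~\ref{Preliminaries} collects what we need about invariant sets, minimal types and groups.
Section~\ref{Main} proves the results stated above, assuming Lemma~\ref{rigidity}.
That lemma is the only place where groups are used, and it is proved in Section~\ref{Technical}.

\section{Preliminaries}\label{Preliminaries}

\subsection{General notation and terminology}

Except in the proof of Corollary~\ref{simple case}, $T$ is an $\omega$-categorical supersimple theory
and $\mcM$ is a sufficiently saturated and homogeneous model of it.
Elements, sets, types, $\acl$ and $\dcl$ are taken in $\mcM\meq$, and a finite tuple is identified with an imaginary element.
The letters $A, B, C, D, N$ denote finite sets unless something else is said, and $AB$ means $A \cup B$.
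We write $\stp(x/A)$ for $\tp(x/\acl(A))$, and $x \ind_A B$ if $\tp(x/AB)$ does not fork over $A$.
Elements $x$ and $y$ are {\em interalgebraic} over a set $X$ if $\acl(Xx) = \acl(Xy)$.
A set or relation is {\em $A$-invariant} if it is preserved by all automorphisms that fix $A$ pointwise.

The following is a standard consequence of the Ryll-Nardzewski theorem.

\begin{fact}\label{categoricity}
Let $A$ be finite. Naming $A$ preserves $\omega$-categoricity and supersimplicity.
On a finite product of sorts, every $A$-invariant relation is $A$-definable and every $\acl(A)$-invariant relation is $\acl(A)$-definable.
In particular, the class of $x$ under an $A$-invariant equivalence relation is an imaginary element of $\dcl(Ax)$.
\end{fact}

\noindent
The next facts can be found in \cite{Kim, Wag}. We use them, as well as the usual rules for $\ind$, without further reference.
The first two rely on elimination of hyperimaginaries \cite{BPW}.

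\begin{fact}\label{supersimplicity}
(i) The independence theorem holds over algebraically closed sets.\\
(ii) For all $x$ and $A$ there is $b \in \acl(A)$ such that $x \ind_b A$ and $b$ is algebraic over a finite part of any Morley sequence in $\stp(x/A)$.
We call $b$ a {\em canonical base} of $\stp(x/A)$.\\
(iii) $\su(x/Ay) + \su(y/A) \leq \su(xy/A) \leq \su(x/Ay) \oplus \su(y/A)$, with equality if the ranks are finite.\\
(iv) A type of rank $\alpha$ has extensions of every rank $\beta \leq \alpha$.\\
(v) If $x \ind_A y$, then $\acl(Ax) \cap \acl(Ay) = \acl(A)$.
\end{fact}

\subsection{Invariant sets and internality}

In this subsection $E$ is an algebraically closed $A$-invariant set of imaginaries, where $A$ is finite.
The set $E$ need not be small, so $x \ind_B E$ means that $x \ind_B e$ for all finite tuples $e$ from $E$,
and $\su(x/BE)$ is the least value of $\su(x/Be)$.

\begin{defin}\label{principal}{\rm
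(i) $\stp(x/A)$ is {\em almost $E$-internal} if $x \in \acl(BE)$ for some finite $B \supseteq A$ with $x \ind_A B$.\\
(ii) Interalgebraicity over $AE$ is an $A$-invariant equivalence relation on the sort of $x$.
We denote the class of $x$ by $[x]_{AE}$. It belongs to $\dcl(Ax)$.\\
(iii) $\stp(x/A)$ is {\em $E$-principal} if all its realizations are interalgebraic over $AE$,
or equivalently, if $[x]_{AE} \in \acl(A)$.
}\end{defin}

\begin{lem}\label{trace}
For every finite tuple $t$ which contains $A$ there is a finite tuple $e(t)$ from $\acl(t) \cap E$ such that $t \ind_{e(t)} E$.
\end{lem}

\noindent
{\bf Proof.}
By supersimplicity there is $x \in E$ such that $t \ind_x E$.
Let $e(t)$ be a canonical base of $\stp(x/t)$.
A Morley sequence in this type lies in $E$, so $e(t) \in \acl(t) \cap E$.
From $t \ind_{e(t)} x$ and $t \ind_{e(t)x} E$ we get $t \ind_{e(t)} E$.
\hfill $\square$

\subsection{Minimal types}

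A {\em minimal} type is a strong type of SU-rank~1 over a finite set, which we call its base.
We say that $\stp(x/A)$ is {\em nonorthogonal} to a minimal type $q$ if there are a finite $B$, containing $A$ and the base of $q$,
and a realization $y$ of $q$ such that $x \ind_A B$ and $y \in \acl(Bx) \setminus \acl(B)$.

\begin{fact}\label{nonorthogonality}{\rm \cite[Chapter 5]{Wag}}
Every nonalgebraic strong type of finite rank is nonorthogonal to a minimal type.
On minimal types, nonorthogonality is an equivalence relation, which we denote by $\sim$.
\end{fact}

\noindent
By Fact~\ref{categoricity}, a minimal type $q$ is determined by its restriction to a finite subset of the algebraic closure of its base,
and we take this subset to be the base.
So $\sim$ induces a definable equivalence relation on the conjugates of the base, and the class $[q]$ of the base is an imaginary element.
An automorphism $\sigma$ fixes $[q]$ if and only if $\sigma(q) \sim q$.
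Hence $[q]$ and $[q']$ are interdefinable if $q \sim q'$.

Suppose that $y, y_1, \ldots, y_k$ have minimal types over $B$ and $y \in \acl(By_1 \ldots y_k)$.
By passing to a minimal subset of the $y_i$ and adding all but one of its members to $B$, we see that
\begin{equation}\label{some pair}
\stp(y/B) \sim \stp(y_i/B) \quad \text{for some } i.
\end{equation}

\begin{defin}{\rm
Let $q$ be minimal. We call $\stp(x/A)$ {\em almost $q$-internal} if $[q] \in \acl(A)$ and
there are $B \supseteq A$ and $y_1, \ldots, y_k$ such that $x \ind_A B$, $x \in \acl(By_1 \ldots y_k)$,
and every $\stp(y_i/B)$ is minimal and nonorthogonal to $q$.
}\end{defin}

\noindent
The next three lemmas are forms of the usual semi-minimal analysis (compare \cite{Cha}).
We prove them in the shape in which they will be used.

\begin{lem}\label{internal}
Suppose that $\stp(x/A)$ is almost $q$-internal and $A \subseteq A'$.\\
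(i) $\stp(x/A')$ is almost $q$-internal.\\
(ii) If $\stp(x/A')$ is nonorthogonal to a minimal type $q'$, then $q' \sim q$.\\
(iii) Suppose that $q' \sim q$, that the base of $q'$ is contained in $A'$, and that $E$ is algebraically closed and $A'$-invariant
and contains all realizations of $q'$. Then $\stp(x/A')$ is almost $E$-internal.
\end{lem}

\noindent
{\bf Proof.}
(i) Move the witnesses $B, \bar{y}$ over $\acl(Ax)$ so that $B \ind_{Ax} A'$. Then $x \ind_{A'} B$.
Replace $B$ by $A'B$ and discard those $y_i$ which become algebraic.

(ii) Let $B'$ and $y'$ witness the nonorthogonality. By~(i) there are witnesses $B \supseteq B'$ and $\bar{y}$
for the almost $q$-internality of $\stp(x/B')$.
Since $x \ind_{B'} B$, we have $y' \in \acl(B\bar{y}) \setminus \acl(B)$. Now use~(\ref{some pair}).

(iii) Take witnesses $B \supseteq A'$ and $y_1, \ldots, y_k$ as given by~(i).
For each $i$ there is $B_i \supseteq B$ such that $y_i \ind_B B_i$ and $y_i$ is interalgebraic over $B_i$ with a realization of $q'$.
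We may choose these sets one at a time so that $B_i \ind_{By_i} x\bar{y}B_1 \ldots B_{i-1}$.
Then $x \ind_{A'} BB_1 \ldots B_k$ and $x \in \acl(BB_1 \ldots B_kE)$.
\hfill $\square$

\begin{lem}\label{reduction}
If $0 < \su(x/A) < \omega$, then there are a minimal type $q$ and $x_1 \in \acl(Ax) \setminus \acl(A)$
such that $\stp(x_1/A)$ is almost $q$-internal.
\end{lem}

\noindent
{\bf Proof.}
Let $q$ be minimal and nonorthogonal to $\stp(x/A)$, as witnessed by $B$ and $y$.
Let $x_1$ be a canonical base of $\stp(By/Ax)$. Since $By$ forks with $x$ over $A$, we have $x_1 \notin \acl(A)$.
Take a Morley sequence $(B_iy_i : i \geq 1)$ in this type, and let $q_i$ be the conjugate of $q$ which corresponds to $B_i$.
Choose $k > \su(x/A)$ so that $x_1 \in \acl(B_1y_1 \ldots B_ky_k)$, and put $B^* = B_1 \ldots B_k$.

The tuples $x, B_1, \ldots, B_k$ are independent over $A$. Hence every $y_i$ lies in $\acl(B^*x) \setminus \acl(B^*)$.
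By the choice of $k$, one of the $y_i$ is algebraic over $B^*$ and the others.
By~(\ref{some pair}) there are $i \neq j$ with $[q_i] = [q_j]$, and this element belongs to $\acl(B_i) \cap \acl(B_j) = \acl(A)$.
All $q_i$ are conjugate to $q$ over $\acl(A)$, so $[q] \in \acl(A)$ and $q_i \sim q$ for every $i$.
Thus $B^*$ and $y_1, \ldots, y_k$ are witnesses as required.
\hfill $\square$

\begin{lem}\label{finitely many classes}
Suppose that $\su(x/A) < \omega$, $A \subseteq A'$, and $\stp(x/A')$ is nonorthogonal to a minimal type $q$.
Then $[q] \in \acl(Ax)$.
\end{lem}

\noindent
{\bf Proof.}
We use induction on $\su(x/A)$, which is positive.
By Lemma~\ref{reduction} there are $q_1$ and $x_1 \in \acl(Ax) \setminus \acl(A)$ such that $\stp(x_1/A)$ is almost $q_1$-internal.
Let $B$ and $y$ witness that $\stp(x/A')$ is nonorthogonal to $q$.
If $y \in \acl(Bx_1)$, then $\stp(x_1/A')$ is nonorthogonal to $q$.
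In this case $q \sim q_1$ by Lemma~\ref{internal}~(ii), so $[q] \in \acl(A)$.
Otherwise $Bx_1$ and $y$ witness that $\stp(x/A'x_1)$ is nonorthogonal to $q$, and the induction hypothesis applies over $Ax_1$.
\hfill $\square$

\subsection{Groups}

The first fact is the group configuration theorem of Ben-Yaacov, Toma\v{s}i\'{c} and Wagner, in the $\omega$-categorical case.
For an arbitrary simple theory the group is only almost hyperdefinable.
When the theory is $\omega$-categorical and the configuration consists of imaginaries over a finite set, it is definable in $\mcM\meq$.

\begin{fact}\label{group configuration}{\rm \cite{BTW02, BTW04, TW}}
Let $C$ be finite and let imaginaries $x_{ij}$, $0 \leq i < j \leq 3$, be attached to the edges of the complete graph on four vertices.
Suppose that in every triangle each of the three elements is algebraic over $C$ and the other two,
and that any three elements which do not form a triangle are independent over $C$.
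Then there are a finite $C' \supseteq C$, independent from $(x_{ij})_{i<j}$ over $C$,
a $C'$-definable group $G$ and $g, h \in G$ such that $g$, $h$ and $gh$ are interalgebraic over $C'$ with
$x_{01}$, $x_{12}$ and $x_{02}$, respectively.
\end{fact}

\noindent
Two subgroups are {\em commensurable} if their intersection has finite index in both.
The second fact is due to Evans and Wagner.

\begin{fact}\label{subgroups}{\rm \cite{EW}}
Let $G$ be a group definable over a finite set $C$ in an $\omega$-categorical supersimple theory.
Then every subgroup of $G$ which is definable with parameters is commensurable with an $\acl(C)$-definable subgroup.
\end{fact}

\noindent
We also need a version of Ziegler's lemma on pairwise independent triples.
Its proof is the standard argument with stabilizers (see \cite{PSW} and \cite[Chapter~4]{Wag}).

\begin{lem}\label{coset}
Let $G$ be a $D$-definable group and let $g, h \in G$.
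Suppose that $g$, $h$ and $gh$ are pairwise independent over $D$ and that each has rank $m < \omega$ over $D$.
Then there is an $\acl(D)$-definable subgroup $K$ of $G$ such that every element of $K$ has rank at most $m$ over $D$
and the coset $hK$ belongs to $\acl(D)$.
\end{lem}

\noindent
{\bf Proof.}
Let $S$ be the set of $k \in G$ for which there is $x$ such that both $x$ and $xk$ realize $\stp(gh/D)$ and have rank $m$ over $Dk$.
Then $S = S^{-1}$. If $k \in S$ and $x$ is as above, then $\su(k/D) = \su(k/Dx) = \su(xk/Dx) \leq m$.
Suppose that $k, k' \in S$ are independent over $D$.
The independence theorem gives $x \ind_D kk'$ which witnesses both $k^{-1} \in S$ and $k' \in S$,
where $kk'$ denotes the pair. Then $xk^{-1}$ witnesses that the product $k \cdot k'$ belongs to $S$.

Let $h'$ realize $\stp(h/D)$ with $h' \ind_D h$.
By the independence theorem there is $g'$, independent from $(h, h')$ over $D$, such that $(g', h)$ and $(g', h')$ both realize $\stp(g, h/D)$.
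Then $g'h$ witnesses that $h^{-1}h' \in S$. This element has rank $m$ over $D$.

Let $K$ be the subgroup generated by $S$. It is $\acl(D)$-definable by Fact~\ref{categoricity}.
We have $hK = h'K$, so this coset belongs to $\acl(D)$.
Now let $k = k_1 \cdots k_r$ with all $k_i \in S$, and choose $t \in S$ of rank $m$ over $D \cup \{k_1, \ldots, k_r\}$.
Every product $tk_1 \cdots k_i$ has rank $m$ over this set, so by induction on $i$ it belongs to $S$ and is independent from the set over $D$.
Hence $\su(k/D) = \su(tk/Dt) \leq m$.
\hfill $\square$

\section{Internal types and types of rank $\omega$}\label{Main}

\noindent
In this section we prove the results of the introduction. They depend on the following lemma, whose proof is postponed to Section~\ref{Technical}.

\begin{lem}\label{rigidity}
Let $E$ be algebraically closed and $A$-invariant. Suppose that $\stp(z/A)$ has finite rank and is $E$-principal.
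If $u \in \acl(AzE)$, then $[u]_{AE} \in \acl(Az)$.
\end{lem}

\noindent
{\bf Proof of Theorem~\ref{second main result}.}
Part~(ii) follows from part~(i) and Lemma~\ref{rigidity}, so we prove~(i).
Choose $B \supseteq A$ with $z \ind_A B$ and $z \in \acl(BE)$, and let $(z_i : i \geq 1)$ be a Morley sequence in $\stp(z/B)$.
It is also a Morley sequence in $\stp(z/A)$, and it is contained in $\acl(BE)$.
By supersimplicity there is $n$ such that $B$ is independent from the whole sequence over $AEz_1 \ldots z_n$.
Put $w = (z_1, \ldots, z_n)$ and $w' = (z_{n+1}, \ldots, z_{2n})$, where we may assume that $n \geq 1$. Then $w' \in \acl(AwE)$.

As $E$ is $A$-invariant, $w$ and $w'$ have the same finite rank over $AE$, so they are interalgebraic over $AE$.
Since $w \ind_A w'$, the element $[w]_{AE} = [w']_{AE}$ belongs to $\acl(A)$.
Thus $\stp(w/A)$ is $E$-principal, and Lemma~\ref{rigidity} gives $[z_{n+1}]_{AE} \in \acl(Aw)$.
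This element also belongs to $\dcl(Az_{n+1})$, and $z_{n+1} \ind_A w$. So it belongs to $\acl(A)$, which proves~(i).
\hfill $\square$
\\

\noindent
We turn to Theorem~\ref{first main result}. Until its proof is complete,
\begin{itemize}
\item[] {\bf we assume, for a contradiction, that some type has infinite SU-rank.}
\end{itemize}

\begin{defin}{\rm
For a set $X$, let $\cl(X) = \{x \in \mcM\meq : \su(x/X) < \omega\}$.
}\end{defin}

\noindent
By Fact~\ref{supersimplicity}~(iii), $\cl$ is a closure operator. The set $\cl(X)$ is algebraically closed and $X$-invariant.

\begin{lem}\label{finite classes}
Let $P$ be the class of $x$ under a $C$-invariant equivalence relation.
If all members of this class belong to $\cl(Cx)$, then $x \in \cl(CP)$.
\end{lem}

\noindent
{\bf Proof.}
Let $x'$ realize $\tp(x/CP)$ with $x' \ind_{CP} x$. Then $x'$ is in the class $P$, so
$\su(x/CP) = \su(x'/CPx) \leq \su(x'/Cx) < \omega$.
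\hfill $\square$

\begin{lem}\label{geometric type}
After naming a finite set, there is a complete type $p$ over $\es$ of rank $\omega$ such that any two distinct realizations of $p$ are independent.
\end{lem}

\noindent
{\bf Proof.}
Some type has rank exactly $\omega$, and it does not fork over some finite set, which we name. So there is $x$ with $\su(x) = \omega$.
Let $a$ be the class of $x$ under the equivalence relation $\cl(x_1) = \cl(x_2)$ on the realizations of $\tp(x)$.
Then $a \in \dcl(x)$, and $x \in \cl(a)$ by Lemma~\ref{finite classes}. Hence $\cl(a) = \cl(x)$ and $p = \tp(a)$ has rank $\omega$.
If two realizations $a, a'$ of $p$ are dependent, then each has finite rank over the other.
So $\cl(a) = \cl(a')$, and therefore $a = a'$.
\hfill $\square$
\\

\noindent
We fix such a type $p$. If $a$ realizes $p$, then $a \in \cl(X)$ if and only if $a$ forks with $X$.
Consequently
\begin{equation}\label{foreign}
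a \ind C \ \Longrightarrow \ a \ind \cl(C).
\end{equation}
It also follows, by the symmetry of forking, that $\cl$ has the exchange property for realizations of $p$, over any set of parameters.
So $\cl$ defines a pregeometry on the realizations of $p$ in which independence is forking independence.
By Lemma~\ref{geometric type}, the closure of a point in this pregeometry is the point itself.

If $a$ realizes $p$ and $a \ind C$, we let $P_C(a)$ denote the class of $a$ under the equivalence relation $\cl(Cx_1) = \cl(Cx_2)$
on the realizations of $p$. Lemma~\ref{finite classes} shows that $a$ has finite rank over $C \cup \{P_C(a)\}$.

\begin{lem}\label{fibration}
There are independent realizations $c_1, \ldots, c_k, a$ of $p$, a finite tuple $N$ and a minimal type $q$ such that,
with $\bar{c} = (c_1, \ldots, c_k)$,
\begin{itemize}
\item[(a)] $\bar{c} \subseteq N \subseteq \acl(\bar{c}a)$ and $0 < \su(a/N) < \omega$, and
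\item[(b)] $\stp(a/N)$ is almost $q$-internal. In particular, $[q] \in \acl(N)$.
\end{itemize}
\end{lem}

\noindent
{\bf Proof.}
Let $(a_i : i \geq 1)$ be a Morley sequence in an extension of $p$ which has rank~1 and is over a finite set $B$.
Every $a_i$ forks with $B$, so by supersimplicity the sequence is not independent over $\es$.
Let $k$ be maximal such that $a_1, \ldots, a_{k+1}$ are independent, and put $\bar{c} = (a_1, \ldots, a_k)$ and $a = a_{k+1}$.
By indiscernibility, every $a_j$ with $j > k$ belongs to $\cl(\bar{c}a) \setminus \cl(\bar{c})$, so $P_{\bar{c}}(a_j) = P_{\bar{c}}(a)$.
These infinitely many elements have the same type over $\bar{c}$, and hence over $\bar{c} \cup \{P_{\bar{c}}(a)\}$.
So the latter set satisfies~(a).

Choose $N$ satisfying~(a) with $\su(a/N)$ as small as possible.
By Lemma~\ref{reduction} there are $q$ and $x_1 \in \acl(Na) \setminus \acl(N)$ such that $\stp(x_1/N)$ is almost $q$-internal.
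We have $\su(a/Nx_1) < \su(a/N)$, so $a \in \acl(Nx_1)$ by the choice of $N$. This gives~(b).
\hfill $\square$
\\

\noindent
From now on,
\begin{itemize}
\item[] {\bf $\bar{c}$, $a$, $N$ and $q$ are as in Lemma~\ref{fibration}.}
\end{itemize}
We think of $N$ as a fibre through $a$, in a fibration of $p$ which depends on the parameter $\bar{c}$.
The next lemma makes this parameter move inside a set of finite rank.

\begin{lem}\label{moving}
Let $B$ be finite with $B \ind \bar{c}a$. There is a finite $C \supseteq B$ with the following properties.\\
(i) $\bar{c} \subseteq \cl(C)$ and $a \ind_N \cl(C)$. Moreover, $a \ind C$.\\
(ii) Suppose that $\bar{c}'N'$ realizes $\stp(\bar{c}N/Ca)$ and $\bar{c}' \ind_{Ca} \bar{c}$.
Then $\bar{c} \ind_a \bar{c}'$ and $a \in \dcl(NN')$.
\end{lem}

\noindent
{\bf Proof.}
For $i = 1, \ldots, k$ in turn, choose $B_i$ with $\su(c_i/B_i) = 1$ and $B_i \ind_{c_i} \bar{c}aBB_1 \ldots B_{i-1}$.
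Then the tuples
\begin{equation}\label{blocks}
a, \quad B, \quad B_1c_1, \quad \ldots, \quad B_kc_k
\end{equation}
are independent. Let $C = BB_1 \ldots B_k$. Then $\bar{c} \subseteq \cl(C)$ and $a \ind C$.
By~(\ref{foreign}) we get $a \ind_{\bar{c}} \cl(C)$. Since $\bar{c} \subseteq N \subseteq \acl(\bar{c}a)$, this gives $a \ind_N \cl(C)$.

Now let $\bar{c}'N'$ be as in~(ii). The independence of the tuples~(\ref{blocks}) gives $c'_i \ind_{B_i} Cac'_1 \ldots c'_{i-1}$.
Together with $\bar{c}' \ind_{Ca} \bar{c}$ this yields
\[ c'_i \ind_{B_i} Ca\bar{c}c'_1 \ldots c'_{i-1}. \]
So the tuples~(\ref{blocks}) remain independent when each $c'_i$ is added to $B_ic_i$.
Also $c'_i \neq c_i$, because $c'_i \ind_{B_i} c_i$ and $c_i \notin \acl(B_i)$. Hence $c_i \ind c'_i$ by Lemma~\ref{geometric type}.
It follows that the $2k+1$ elements of $a\bar{c}\bar{c}'$ are independent, and in particular $\bar{c} \ind_a \bar{c}'$.

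Suppose that $a'$ realizes $\tp(a/NN')$. Then $a' \in \cl(N) \cap \cl(N') \subseteq \cl(\bar{c}a) \cap \cl(\bar{c}'a)$.
In a pregeometry, the closures of two subsets of an independent set intersect in the closure of their intersection.
Thus $a' \in \cl(a)$, so $a' = a$.
\hfill $\square$

\begin{lem}\label{isotrivial}
$[q] \in \acl(\es)$.
\end{lem}

\noindent
{\bf Proof.}
Let $C$ be given by Lemma~\ref{moving} with $B = \es$, and put $P = P_C(a)$.
Every realization of $\tp(a/CN)$ is independent from $C$ and belongs to $\cl(N) \subseteq \cl(Ca)$, so it lies in the class $P$.
Hence $P \in \dcl(CN)$.

Since $a \ind_N C$, the type $\stp(a/CNP)$ is nonalgebraic and has finite rank.
So it is nonorthogonal to a minimal type $q'$, and $q' \sim q$ by Lemma~\ref{internal}~(ii).
As $\su(a/CP)$ is finite, Lemma~\ref{finitely many classes} gives
\[ [q] \in \acl(CPa) = \acl(Ca). \]
We also have $[q] \in \acl(N) \subseteq \acl(\bar{c}a)$.
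Take $\bar{c}'N'$ as in Lemma~\ref{moving}~(ii). It is conjugate to $\bar{c}N$ over $\acl(Ca)$, so $[q] \in \acl(\bar{c}'a)$.
From $\bar{c} \ind_a \bar{c}'$ we conclude that $[q] \in \acl(a)$.

Finally, let $a' \neq a$ realize $\stp(a/N)$. Since $[q] \in \acl(N)$, we get $[q] \in \acl(a')$ as well.
But $a \ind a'$ by Lemma~\ref{geometric type}, so $[q] \in \acl(\es)$.
\hfill $\square$
\\

\noindent
{\bf Proof of Theorem~\ref{first main result}.}
Let $q'$ be a conjugate of $q$ over $\acl(\es)$ whose base $B$ is independent from $\bar{c}a$.
By Lemma~\ref{isotrivial}, $q' \sim q$.
Let $C \supseteq B$ be given by Lemma~\ref{moving} and put $E = \cl(C)$.
Then $E$ contains $C$, $\bar{c}$ and all realizations of $q'$.
Moreover, $a \ind_N E$ and $a \notin \acl(N)$, so
\begin{equation}\label{not algebraic}
a \notin \acl(NE).
\end{equation}
Let $O = [a]_{CE}$, the class of $a$ under interalgebraicity over $E$.

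By Lemma~\ref{internal}~(iii), $\stp(a/CN)$ is almost $E$-internal.
So by Theorem~\ref{second main result}~(i), every realization $a'$ of this type is interalgebraic with $a$ over $NE$.
As $N \subseteq \acl(\bar{c}a) \cap \acl(\bar{c}a')$ and $\bar{c} \subseteq E$, the elements $a$ and $a'$ are in fact interalgebraic over $E$.
Therefore
\begin{equation}\label{orbit}
O \in \acl(CN).
\end{equation}

Put $A = C \cup \{O\}$, so that $\acl(Aa) = \acl(Ca)$.
The type $\stp(a/A)$ is $E$-principal by the definition of $O$, and it has finite rank by Lemma~\ref{finite classes}.
We have $N \subseteq \acl(AaE)$, so Lemma~\ref{rigidity} gives $[N]_{AE} \in \acl(Ca)$.

Take $\bar{c}'N'$ as in Lemma~\ref{moving}~(ii). Since $N'$ is conjugate to $N$ over $\acl(Ca)$, we get $[N']_{AE} = [N]_{AE}$.
Using~(\ref{orbit}) we obtain
\[ a \in \dcl(NN') \subseteq \acl(NAE) = \acl(NE). \]
This contradicts~(\ref{not algebraic}), so every type has finite rank.
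\hfill $\square$
\\

\noindent
{\bf Proof of Corollary~\ref{simple case}.}
Now $\mcM$ is only assumed to be $\omega$-categorical and simple.
Name the finite set, so that the type is $\tp(a)$, and suppose that its rank is an ordinal.
Its set $X$ of realizations is $\es$-definable.
Let $\mcX$ be the structure with universe $X$ whose relations are all the $\es$-definable relations on $X$.
It is $\omega$-categorical, and for tuples and parameters from $X$, dividing is the same in $\mcX$ as in $\mcM$.
Hence $\mcX$ is supersimple. By Theorem~\ref{first main result}, $a$ has some finite rank $n$ in $\mcX$.

Suppose that $B_0 \subseteq \ldots \subseteq B_k$ are arbitrary small sets such that $\su(a/B_j)$ strictly decreases with $j$.
For each $j$ in turn, choose an infinite sequence $I_j$ in $X$ such that $I_j$ followed by $a$ is a Morley sequence over $B_j$
and $I_j \ind_{B_ja} B_kI_0 \ldots I_{j-1}$.
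Then $a \ind_{B_j} I_0 \ldots I_j$. Also $a \ind_{I_j} B_j$, since $\tp(a/B_jI_j)$ is finitely satisfiable in $I_j$.
Therefore $\su(a/I_0 \ldots I_j) = \su(a/B_j)$ for every $j$.
This gives a forking chain of length $k$ in $\mcX$, so $k \leq n$. Hence $\su(a) \leq n$.
\hfill $\square$

\begin{exam}\label{projective space}{\rm
Consider an infinite dimensional vector space over an algebraically closed field $F$, with $F$ as a second sort.
This structure is superstable but not $\omega$-categorical.
The type $p$ of a point of the associated projective space has rank $\omega$, and distinct points are independent.
We can take $\bar{c}$ to be a single point $c$ and $N$ to consist of $c$ and the line through $c$ and $a$.
Let $C$ span a projective line $\ell$ on which $c$ is generic, and let $E = \cl(C)$.
The class $O$ is the plane spanned by $\ell$ and $a$, with $\ell$ removed. It is an affine plane, with a group of translations isomorphic to $F^2$.
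As $c$ moves along $\ell$, the lines through $c$ are the orbits of infinitely many pairwise noncommensurable subgroups.
So Lemma~\ref{rigidity} fails here, for the same reason as Fact~\ref{subgroups} does.
}\end{exam}

\section{Proof of Lemma~\ref{rigidity}}\label{Technical}

\noindent
In this section $T$ is any $\omega$-categorical supersimple theory, and the assumptions of Section~\ref{Main} about $p$ are not used.
The idea is that the realizations of an $E$-principal type behave like the points of an affine space whose vectors lie in $E$.
Two points determine a ``difference'' in $E$, and the differences between four points form a group configuration.
The fibres of a quotient $u$ of $z$ then correspond to the cosets of a subgroup.
By Fact~\ref{subgroups} this subgroup cannot vary with the parameters used to define $u$.

\medskip

\noindent
{\bf Lemma~\ref{rigidity}}{\em \
Let $E$ be algebraically closed and $A$-invariant. Suppose that $\stp(z/A)$ has finite rank and is $E$-principal.
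If $u \in \acl(AzE)$, then $[u]_{AE} \in \acl(Az)$.
}

\medskip

\noindent
{\bf Proof.}
We use the notation $e(t)$ of Lemma~\ref{trace}. Let $C = e(Az)$.
Replacing $A$ by $AC$ changes neither $\acl(Az)$ nor the relation of interalgebraicity over $AE$, and it preserves the hypotheses.
So we may assume that
\begin{equation}\label{normalization}
C \subseteq A \cap E \quad \text{and} \quad Az \ind_C E.
\end{equation}
We may also assume that every tuple $e(t)$ below contains $C$.
Choose $c \in E$ with $u \in \acl(Azc)$, and put
\[ n = \su(z/A), \qquad m = \su(z/Acu). \]

\medskip
\noindent
{\em Step 1: a group.}
Put $z_2 = z$. Choose realizations $z_0, z_1, z_3$ of $\stp(z/A)$ such that $z_0, z_1, z_2, z_3$ are independent over $A$ and
\begin{equation}\label{generic points}
z_0z_1z_3 \ind_A zcu.
\end{equation}
Since $E$ is $A$-invariant, (\ref{normalization}) gives $Az_i \ind_C E$ for every $i$. Hence
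\begin{equation}\label{rank in E}
\su(x/Cy) = \su(x/Az_iy) \quad \text{for all tuples $x, y$ from $E$ and all $i$.}
\end{equation}
For $i < j$ let $e_{ij} = e_{ji} = e(Az_iz_j)$.
As $\stp(z/A)$ is $E$-principal, $z_j \in \acl(Az_iE)$ for all $i \neq j$.
Because $Az_iz_j \ind_{e_{ij}} E$, it follows that
\begin{equation}\label{differences}
z_j \text{ and } e_{ij} \text{ are interalgebraic over } Az_i.
\end{equation}
Suppose that some of the $e_{ij}$ label the edges of a connected graph with $r+1$ vertices, one of which is $i$.
By~(\ref{differences}) they are together interalgebraic over $Az_i$ with the other $r$ points $z_j$.
By~(\ref{rank in E}) they have rank $rn$ over $C$.
So one edge has rank $n$, two or three edges of a triangle have rank $2n$, and three edges which do not form a triangle have rank $3n$.
Thus the $e_{ij}$ satisfy the hypotheses of Fact~\ref{group configuration}.

We obtain a finite $C' \supseteq C$, a $C'$-definable group $G$ and $g, h \in G$ such that
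$g$, $h$ and $gh$ are interalgebraic over $C'$ with $e_{01}$, $e_{12}$ and $e_{02}$, respectively.
After applying an automorphism which fixes $C$ and all $e_{ij}$, we may assume that
\begin{equation}\label{extra parameters}
C' \ind_C Az_0z_1z_2z_3cu.
\end{equation}

\medskip
\noindent
{\em Step 2: a subgroup.}
Let $d = e(Az_1cu)$ and $D = Az_0cud$.
We claim that $e_{01}$, $e_{12}$ and $e_{02}$ are pairwise independent over $D$ and that each has rank $m$ over $D$.

Since $Az_1cu \ind_d E$, we get from~(\ref{generic points}) and~(\ref{differences}) that
\begin{equation}\label{first rank}
\su(e_{12}/cd) = \su(e_{12}/Az_1cu) = \su(z/Az_1cu) = m.
\end{equation}
We have $u \in \acl(Azc) \subseteq \acl(Az_1ce_{12})$, so $d \in \acl(Az_1ce_{12})$.
By~(\ref{rank in E}), $d \in \acl(Cce_{12})$. Together with~(\ref{first rank}) this gives
\[ \su(d/Cc) = \su(e_{12}/Cc) - m \leq n - m. \]
Also $\su(e_{01}/Az_0cu) = \su(z_1/Az_0cu) = n$. Adding $d$ to the base lowers this rank by at most $n-m$, so
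\begin{equation}\label{second rank}
\su(e_{01}/D) \geq m.
\end{equation}
Next, $\acl(De_{01}) = \acl(Az_0z_1cu)$. Hence~(\ref{generic points}) and~(\ref{differences}) give
\begin{equation}\label{third rank}
\su(e_{02}/De_{01}) = m \quad \text{and} \quad \su(e_{02}/D) \leq \su(z/Az_0cu) = m.
\end{equation}
By~(\ref{second rank}) and~(\ref{third rank}), the triple $(e_{01}, e_{12}, e_{02})$ has rank at least $2m$ over $D$.
Any two of its members are together interalgebraic with the triple over $D$.
By~(\ref{first rank}) and~(\ref{third rank}), each of $e_{12}$ and $e_{02}$ has rank at most $m$ over $D$.
So the triple has rank exactly $2m$, and $e_{12}$ and $e_{02}$ have rank exactly $m$.
By~(\ref{third rank}) the same holds for $e_{01}$, and the claim follows.

By~(\ref{extra parameters}), the claim also holds over $DC'$.
So $g$, $h$ and $gh$ satisfy the hypotheses of Lemma~\ref{coset} over $DC'$.
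Let $K$ be the subgroup given by that lemma.
By Fact~\ref{subgroups}, $K$ is commensurable with an $\acl(C')$-definable subgroup $K_0$.
Let $\bar{h}$ be the coset $hK_0$, as an imaginary element.
The coset $hK$ meets only finitely many left cosets of $K_0$, and $hK_0$ is covered by finitely many left cosets of $K$. Therefore
\begin{equation}\label{the coset}
\bar{h} \in \acl(DC') \quad \text{and} \quad \su(h/C'\bar{h}) \leq m.
\end{equation}

\medskip
\noindent
{\em Step 3: the quotient does not move.}
Put $Y = Az_0z_1C'$. Then $h$ and $z$ are interalgebraic over $Y$. As $K_0$ is $\acl(C')$-definable,
\begin{equation}\label{no c}
\bar{h} \in \acl(Yz).
\end{equation}
By~(\ref{generic points}) and~(\ref{extra parameters}) we have
\begin{equation}\label{Y is independent}
zcu \ind_A Y.
\end{equation}
Now $u \in \acl(Ych)$, and $\bar{h} \in \acl(Ycu)$ by~(\ref{the coset}).
Moreover, $\su(h/Ycu) = \su(z/Acu) = m$ by~(\ref{Y is independent}). Hence
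\[ m \geq \su(h/Yc\bar{h}) = \su(h/Ycu) + \su(u/Yc\bar{h}) = m + \su(u/Yc\bar{h}), \]
which shows that $u$ and $\bar{h}$ are interalgebraic over $Yc$.

Let $c'u'$ realize $\stp(cu/Yz)$ with $c'u' \ind_{Yz} cu$. Then $c' \in E$, and by~(\ref{no c}), $u'$ and $\bar{h}$ are interalgebraic over $Yc'$.
So $u$ and $u'$ are interalgebraic over $Ycc'$.
From~(\ref{Y is independent}) and the choice of $c'u'$ we get
\[ zcuc'u' \ind_A Y \quad \text{and} \quad u \ind_{Az} u'. \]
By the first of these, $u$ and $u'$ are interalgebraic over $Acc'$, so $[u]_{AE} = [u']_{AE}$.
By the second, this element belongs to $\acl(Azu) \cap \acl(Azu') = \acl(Az)$.
\hfill $\square$

\end{document}
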